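\documentclass[11pt,oneside]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Quat}{\mathbb{H}}
\newcommand{\Rt}{\widetilde{\mathbb{R}}}
\newcommand{\Con}{\mathcal{C}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\gst}{g_{\rm st}}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\Pin}{Pin}
\DeclareMathOperator{\lk}{lk}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Correction terms bound spin fillings and stable four-genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

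\begin{document}
\begin{abstract}
We prove an inequality of $10/8$ type for spin 4-manifolds bounded by a rational homology sphere, in which the boundary enters only through its Heegaard Floer homology. It follows that a knot has positive stable four-genus whenever one of its Manolescu--Owens--Jabuka invariants $\delta_q$ is non-zero, and that any set of knots with bounded four-genus and unbounded $\delta_q$ has infinite rank in the concordance group. We deduce the rank-expansion conjecture of Hedden and Pinz\'on-Caicedo for every pattern of winding number zero whose axis has non-zero equivariant self-linking.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Con$ be the smooth concordance group. The four-genus $g_4$ is a length function on $\Con$, and its homogenisation
\[
\gst(K)=\lim_{n\to\infty}\frac{g_4(nK)}{n},
\]
the \emph{stable four-genus}, extends to a seminorm on $\Con\otimes\R$. Livingston, who introduced it, asked whether it is positive on every knot of infinite order~\cite{Liv}. A standard certificate of infinite order comes from the $q$-fold cyclic branched cover $\Sigma_q(K)$, where $q$ is a prime power. This cover has a distinguished spin structure $\s_0$, and its Heegaard Floer correction term defines the homomorphism
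\[
\delta_q\colon\Con\to\Q,\qquad \delta_q(K)=2d(\Sigma_q(K),\s_0),
\]
of Manolescu and Owens~\cite{MO} and Jabuka~\cite{Jab}. For instance, Golla and Pinz\'on-Caicedo~\cite{GP} proved that $\delta_4$ does not vanish on the Conway knot. That knot therefore has infinite order, a strengthening of Piccirillo's theorem~\cite{Pic} that was obtained independently in~\cite{DKLT}.

One might expect the method to stop there. A single homomorphism to $\Q$ only detects rank one, and $\delta_2$ is unbounded on knots of genus one~\cite{MO}. We show that $\delta_q$ nevertheless controls both the genus and the rank.

\begin{theorem}\label{t:knots}
Let $q$ be a prime power.
\begin{enumerate}
\item If $\delta_q(K)\neq0$, then $\gst(K)>0$.
\item Any set of knots on which $g_4$ is bounded and $\delta_q$ is unbounded has an infinite subset that is linearly independent in $\Con$, and on whose real span $\gst$ is a norm.
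\end{enumerate}
\end{theorem}

This is a consequence of our main result, which is about spin 4-manifolds. All manifolds are smooth, compact, and oriented, and Floer homology has coefficients in $\F=\Z/2\Z$. For a spin rational homology sphere $(Y,\s)$, let $N(Y,\s)$ be the least integer $N\ge0$ such that $U^N\cdot\HF_{\rm red}(Y,\s)=0$.

\begin{theorem}\label{t:main}
Let $W$ be a connected spin 4-manifold whose boundary is a rational homology sphere $(Y,\s)$, and let $N=N(Y,\s)$. Then
\[
-\frac{\sigma(W)}8-\frac{d(Y,\s)}2\ \le\ 3(N+1)\left\lfloor\frac{b^+(W)}2\right\rfloor+N.
\]
\end{theorem}

The passage from Theorem~\ref{t:main} to Theorem~\ref{t:knots} is short. The point is that $d$ is additive under connected sums, while $N$ does not grow.

\begin{proof}[Proof of Theorem~\ref{t:knots}]
If $b_2(W)\geq 1$, the right-hand side in Theorem~\ref{t:main} is at most $2(N+1)b_2(W)$. If $b_2(W)=0$, then $d(Y,\s)=0$. Using both orientations of $W$, we obtain in either case
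\begin{equation}\label{e:b2}
|d(Y,\s)|\le 5\,(N(Y,\s)+1)\,b_2(W).
\end{equation}
Write $N_q(K)=N(\Sigma_q(K),\s_0)$. By Proposition~\ref{p:cover} below, $(\Sigma_q(K),\s_0)$ has a spin filling with $b_2=2(q-1)g_4(K)$, so
\begin{equation}\label{e:genus}
|\delta_q(K)|\le 20\,(q-1)\,(N_q(K)+1)\,g_4(K).
\end{equation}
Let $A\subset\Con$ be generated by $K_1,\dots,K_r$. By Theorem~\ref{t:HF}, every class in $A$ has a representative with $N_q\le\max_i N_q(K_i)$. Hence $|\delta_q|\le c_A\,g_4$ on $A$ for some constant $c_A$. By homogeneity and continuity, $|\delta_q|\le c_A\,\gst$ on $A\otimes\R$. This proves (1).

Since $A$ is arbitrary, $\delta_q$ vanishes on the null space of $\gst$ in $\Con\otimes\R$. It therefore descends to a linear functional on the quotient, which is a normed space. On a finite-dimensional subspace, a linear functional is bounded on bounded sets. So a set as in (2) spans an infinite-dimensional subspace of the quotient, and we choose an infinite subset that is linearly independent there.
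\end{proof}

To prove Theorem~\ref{t:main}, we restrict the Seiberg--Witten map of $W$ to $\Z/4\Z\subset\Pin(2)$ and study it in connective $K$-theory. Ordinary cohomology, which determines $d$, is the quotient of this theory by the Bott class $v$. The Euler class of $H^+(W)$ is divisible by about $b^+(W)/2$ factors of $v$, and so it disappears in that quotient. We remove these factors one at a time, and the torsion order $N$ bounds the cost of each removal.

\subsection{Motivation and perspectives}
Furuta's $10/8$ theorem~\cite{Fur} was extended to manifolds with boundary by Manolescu~\cite{Man14} and J.~Lin~\cite{JLin}. Their boundary terms are defined from the equivariant $K$-theory of the Floer spectrum, which has been computed for few manifolds, and they are not additive under connected sums. Inequalities from $\Pin(2)$-equivariant Floer homology are known for $b^+\le2$~\cite{FLin}. Theorem~\ref{t:main} applies to every value of $b^+$ and needs only the graded module $\HF^+(Y,\s)$. The price is the constant: for $Y=S^3$ it is weaker than Furuta's theorem. Its dependence on $N$ has the correct order; see Remark~\ref{r:sharp}.

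The use of $\Z/4\Z$-equivariant $K$-theory in problems of this kind goes back at least to Stolz~\cite{Stolz}, and Lemma~\ref{l:torsion} is in the spirit of Stoffregen's comparison of the Manolescu invariants of $\#^nY$ with its correction term~\cite{Stof}. The closest precedent for Theorem~\ref{t:knots}(1) is the work of Baraglia and Hekmati~\cite{BH,Bar}, who obtain genus bounds from refinements of $\delta_q$, for $q$ prime, that take the deck transformations into account.

Our principal application is to satellites. Let $P\subset S^1\times D^2$ be a pattern of winding number zero. Hedden and Pinz\'on-Caicedo conjectured that, unless $P\colon\Con\to\Con$ is constant, its image has infinite rank. They conjectured moreover that $P$ is then \emph{rank-expanding}, that is, $\{P(nK)\}_{n\in\Z}$ has infinite rank for some knot $K$~\cite{HP}. Let $O$ be the unknot. The \emph{axis} $\{{\rm pt}\}\times\partial D^2$ lifts to $q$ curves $\eta_0,\dots,\eta_{q-1}$ in $\Sigma_q(P(O))$, which have rational linking numbers.

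\begin{theorem}\label{t:sat}
Let $P$ be a pattern of winding number zero, and suppose that $\lk(\eta_i,\eta_j)\ne0$ for some prime power $q$ and some $i\neq j$. Then $P$ is rank-expanding. In fact, if $T$ is a trefoil, then infinitely many of the knots $P(nT)$, $n\in\Z$, are linearly independent in $\Con$, and $\gst$ is a norm on their real span.
\end{theorem}

The hypothesis says that the equivariant self-linking of the axis is not identically zero; see Remark~\ref{r:eta}. Using instantons, Hedden and Pinz\'on-Caicedo proved that the image has infinite rank when the hypothesis holds with $q=2$. Dai, Hedden, Mallick, and Stoffregen~\cite{DHMS} used involutive Floer homology to prove rank-expansion for patterns that are unknotted by one proper rational tangle replacement, also under a linking hypothesis in the double cover. For results that hold topologically, see~\cite{CK,Liv2}. Those methods cannot apply when $P(O)$ has trivial Alexander polynomial, since then every $P(K)$ is topologically slice.

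There are parallel consequences for 3-manifolds. Following Aceto, Golla, and Larson~\cite{AGL}, let $\varepsilon(Y)$ be the least $k$ such that $Y$ embeds smoothly in $\#^k(S^2\times S^2)$.

\begin{corollary}\label{c:embed}
If $Y$ is an integer homology sphere with $d(Y)\ne0$, then $\varepsilon(\#^nY)\geq cn$ for some $c>0$ and all $n\geq 1$. Any set of integer homology spheres on which $\varepsilon$ is bounded and $d$ is unbounded has infinite rank in $\Theta^3_\Z$.
\end{corollary}

Finally, we return to the Conway knot $C$, all of whose multiples are topologically slice.

\begin{corollary}\label{c:conway}
There is a constant $c>0$ with the following property. If $X$ is a closed spin 4-manifold with $H_1(X;\Z)=0$, and $nC$ bounds a null-homologous surface of genus $g$ in $X\setminus\mathring B^4$, then $b_2(X)+g\ge c|n|$. The same holds for every knot on which some $\delta_q$ is non-zero.
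\end{corollary}

In particular, the smooth stabilising number of $nC$, in the sense of~\cite{CN}, grows linearly. Lower bounds of this kind for other knots were found in~\cite{KMT}. We have not computed $N_4(C)$, so the constant $c$ is not explicit. We also do not settle Livingston's question for knots on which every $\delta_q$ vanishes, nor the conjectures of~\cite{HP} for patterns whose linking numbers all vanish.

\subsection*{Computational Resource Disclosure}
This paper was written by an AI model. The proofs involve no computer calculations, except that the statement of Corollary~\ref{c:conway} for $C$ quotes the computer-assisted inequality $\delta_4(C)\neq0$ from~\cite{GP}.

\section{Spin fillings for $\Sigma_q(K)$}\label{s:cover}

We begin by describing $\s_0$ in a form that also makes sense for surfaces. Let $\widetilde E$ be the $q$-fold cyclic cover of the exterior of $K$. The linking number with $K$ pulls back to $q$ times a class $\xi\in H^1(\widetilde E;\Z)$, and $\xi$ takes the value $1$ on the lifted meridian. The pull-back of the spin structure of $S^3$ restricts to the bounding spin structure on this meridian exactly when $q$ is odd. Thus, after twisting by $(q-1)\xi \bmod 2$, it extends to a spin structure $\s_0$ on $\Sigma_q(K)$. Since $\xi$ is integral, the twist does not change the spin$^c$ structure on $\widetilde E$, and so $\s_0$ induces the spin$^c$ structure used in~\cite{Jab}. The construction is compatible with connected sums and mirror images.

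\begin{proposition}\label{p:cover}
Let $X$ be a closed spin 4-manifold with $H_1(X;\Z)=0$, and suppose that $K$ bounds a connected null-homologous surface $F\subset X\setminus\mathring B^4$ of genus $g$. For every prime power $q$, the pair $(\Sigma_q(K),\s_0)$ bounds a spin 4-manifold $W$ with
\[
b_2(W)=q\,b_2(X)+2(q-1)g.
\]
\end{proposition}

\begin{proof}
The first homology of the exterior of $F$ is infinite cyclic, generated by a meridian. Let $W$ be the corresponding $q$-fold branched cover. Its Betti numbers are well known; see~\cite[Lemmas~2.1 and~2.2]{Bar}. The class $\xi$ extends over the cover of the exterior of $F$. Pull back the spin structure of $X$ to this cover and twist it by $(q-1)\xi$. The result is bounding on the lifted meridian, so it extends over $F\times D^2$, and it restricts to $\s_0$ on $\partial W$.
\end{proof}

\section{Heegaard Floer homology and Floer spectra}\label{s:floer}

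We collect here the results from Floer theory that we use.

\begin{theorem}[Ozsv\'ath--Szab\'o~\cite{OS03,OS04}]\label{t:HF}
Let $(Y,\s)$ and $(Y',\s')$ be spin$^c$ rational homology spheres.
\begin{itemize}
\item $d(-Y,\s)=-d(Y,\s)$ and $d(Y\#Y',\s\#\s')=d(Y,\s)+d(Y',\s')$.
\item $N(-Y,\s)=N(Y,\s)$ and $N(Y\#Y',\s\#\s')=\max\{N(Y,\s),N(Y',\s')\}$.
\item If $(Z,\ft)$ is a negative definite spin$^c$ cobordism from $(Y,\s)$ to $(Y',\s')$, then
\[
d(Y',\s')\ge d(Y,\s)+\Delta(Z,\ft),\qquad\text{where }\ \Delta(Z,\ft)=\tfrac14\bigl(c_1(\ft)^2+b_2(Z)\bigr).
\]
\end{itemize}
\end{theorem}

The second item follows from duality and the K\"unneth formula for $\HF^-$. Indeed, the tensor and torsion products of $\F[U]/U^a$ with $\F[U]/U^b$ are both $\F[U]/U^{\min\{a,b\}}$.

Let $\Pin(2)=S^1\cup jS^1\subset\Quat$. It acts on $\Quat$ by left multiplication, and on a real line $\Rt$ with $S^1$ acting trivially and $j$ acting by $-1$. We write $S^V$ for the one-point compactification of a representation $V$. Equivariant cohomology always means Borel cohomology.

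\begin{theorem}[Manolescu~\cite{Man16,Man14}]\label{t:SW}
Let $W$, $(Y,\s)$, and $N$ be as in Theorem~\ref{t:main}, with $b_1(W)=0$, and let $b=b^+(W)$. There exist integers $\ell,m\ge0$ with $\ell$ even, a finite pointed $\Pin(2)$-complex $I$ with $I^{S^1}\simeq S^{\ell\Rt}$, and a $\Pin(2)$-map
\[
f\colon I\longrightarrow S^{(\ell+b)\Rt\,\oplus\, m\Quat}
\]
with the following properties.
\begin{enumerate}
\item On $I^{S^1}$, the map $f$ is induced by the standard linear inclusion.
\item The restriction $\iota^*\colon\widetilde H^*_{S^1}(I;\F)\to\widetilde H^*_{S^1}(I^{S^1};\F)=\F[U]\,\tau$, where $\tau$ is the Thom class, has kernel annihilated by $U^N$. Its image is generated by $U^h\tau$, where
\[
h=2m-\frac{\sigma(W)}8-\frac{d(Y,\s)}2.
\]
\end{enumerate}
\end{theorem}

Here $I$ is a suspension of the Conley index of $-Y$, and $f$ is the map associated with $W\setminus\mathring B^4$, viewed as a cobordism from $-Y$ to $S^3$. A further suspension makes $\ell$ even. The kernel of $\iota^*$ is the $U$-torsion submodule, by the localisation theorem, and the formula for $h$ is the index formula for the Dirac operator. To state (2) in terms of Heegaard Floer homology, we have used that $\widetilde H^{S^1}_*(I;\F)$ is $\HF^+(-Y,\s)$, up to the usual shift in degree. See~\cite{LM,KLT} for the isomorphism, and~\cite{CG,Ram} for the absolute gradings.

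\section{The inequality}\label{s:proof}

In this section we prove Theorem~\ref{t:main}. We keep the notation of Theorem~\ref{t:SW}. Let $G=\langle j\rangle\cong\Z/4\Z$ and $G_0=G\cap S^1=\{\pm1\}$. If $L$ is the complex line on which $j$ acts by $i$, then as real representations of $G$ we have
\[
\Quat\cong L\oplus L,\qquad 2\Rt\cong L^{\otimes2}.
\]
We give $\Quat$ and $2\Rt$ these complex structures.

We start with ordinary cohomology. Let $\Z^-$ be the orientation module of $\Rt$. Let $u=c_1(L)$, let $\tilde x\in H^1(G;\Z^-)$ be the twisted Euler class of $\Rt$, and let $x$ be its reduction modulo $2$. Then
\[
H^*(G;\F)=\F[u,x]/(x^2),\qquad H^{\rm even}(G;\Z^-)=0,\qquad 2\tilde x=0,\qquad \tilde x^2=c_1(L^{\otimes2})=2u.
\]
For $A\in\{\Z,\Z^-,\F\}$, write $\Hc(A)=\widetilde H^*_G(I;A)$. Since $\ell$ is even, restriction to $I^{S^1}$ is a map $\iota^*\colon\Hc(A)\to H^*(G;A)\,\tau$. All classes below are homogeneous.

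\begin{lemma}\label{l:torsion}\leavevmode
\begin{enumerate}
\item If $z\in\Hc(\F)$ and $\iota^*z$ is a multiple of $x$, possibly zero, then $u^Nz\in x\,\Hc(\F)$.
\item If $z\in\Hc(\F)$ and $\iota^*z=xu^a\tau$, then $h\le a+N$.
\item If $z\in\Hc(\Z^-)$ and $\iota^*z=0$, then $u^{3N+1}z=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $y$ generate $H^1(G_0;\F)$. On $G_0$, both $u$ and $U$ restrict to $y^2$, and $x$ restricts to zero. The Leray--Hirsch theorem, for the bundle with fibre $S^1/G_0$, gives a splitting of $\F[U]$-modules
\begin{equation}\label{e:LH}
\widetilde H^*_{G_0}(I;\F)=\widetilde H^*_{S^1}(I;\F)\oplus y\,\widetilde H^*_{S^1}(I;\F)
\end{equation}
that is compatible with $\iota^*$.

For (1), the restriction of $z$ to $G_0$ lies in the kernel of $\iota^*$. By \eqref{e:LH} and Theorem~\ref{t:SW}, the restriction of $u^Nz$ to $G_0$ is zero. The Gysin sequence of the double cover associated with $G_0\subset G$ shows that $u^Nz$ is a multiple of $x$.

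For (2), use (1) to write $u^Nz=xz'$. Then $\iota^*z'=u^{a+N}\tau$. Restrict $z'$ to $G_0$ and take its first component in \eqref{e:LH}. This class is mapped to $U^{a+N}\tau$ by $\iota^*$, so $h\le a+N$.

For (3), denote reduction modulo $2$ by a bar. By (1), $u^N\bar z=xz'$ for some $z'$. Since $x\,\iota^*z'=0$, the class $\iota^*z'$ is a multiple of $x$, and (1) applies to $z'$ as well. As $x^2=0$, we get $u^{2N}\bar z=0$. Hence
\[
u^{2N}z=2z_1\quad\text{for some }z_1\in\Hc(\Z^-).
\]
The group $H^*(G;\Z^-)$ is concentrated in odd degrees, so $\iota^*\bar z_1$ is a multiple of $x$. By (1), $xu^N\bar z_1=0$. Hence
\[
\tilde x\,u^Nz_1=2z_2\quad\text{for some }z_2\in\Hc(\Z).
\]
Therefore $u^{3N+1}z=2u\cdot u^Nz_1=\tilde x^2u^Nz_1=2\tilde x\,z_2=0$.
\end{proof}

We now pass to connective complex $K$-theory $ku$. Its coefficient ring is $\Z[v]$, with $v$ of cohomological degree $-2$. For a pointed $G$-space $B$, write $ku_G^*(B)$ for the reduced $ku$-cohomology of $EG_+\wedge_GB$. The cofibre sequence $\Sigma^2ku\to ku\to H\Z$ gives an exact sequence
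\begin{equation}\label{e:bott}
\widetilde H_G^{i-1}(B;\Z)\longrightarrow ku_G^{i+2}(B)\xrightarrow{\ v\ }ku_G^{i}(B)\xrightarrow{\ \rho\ }\widetilde H_G^{i}(B;\Z).
\end{equation}
Complex representations have Thom classes in $ku$, and the multiplicative map $\rho$ takes them to the ordinary Thom classes. Euler classes of line bundles obey the formal group law $a+b-vab$. In $ku^*(BG)$, set
\[
u=e(L),\qquad t=1-vu,\qquad w=e(L^{\otimes2})=(1+t)u.
\]
Thus $\rho(u)$ is the class called $u$ above. Since $L^{\otimes4}$ is trivial, we have
\begin{equation}\label{e:rel}
(1+t^2)\,w=2w-vw^2=0.
\end{equation}
Multiplying by $v$ gives $t^4=1$, so $t$ is a unit.

Let $I'=S^{\Rt}\wedge I$, and let $S=S^{(\ell+1)\Rt}$ be its $S^1$-fixed set. The twisted Thom isomorphism for $\Rt$ identifies
\begin{equation}\label{e:thom}
\widetilde H^{*+1}_G(I';\Z)=\Hc(\Z^-),\qquad \widetilde H^{*+1}_G(S;\Z)=H^*(G;\Z^-)\,\tau,
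\end{equation}
compatibly with $u$ and $\iota^*$. Let $\theta\in ku_G^{\ell+2}(S)$ be the restriction of the Thom class of the complex representation $(\ell+2)\Rt$.

\begin{lemma}\label{l:ku}\leavevmode
\begin{enumerate}
\item Multiplication by $v$ is injective on $ku_G^{\rm even}(S)$.
\item $w\,\theta=t\,v\,u^2\,\theta$.
\item Under \eqref{e:thom}, the class $\rho(\theta)$ reduces modulo $2$ to $x\tau$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{e:thom}, $\widetilde H_G^{\rm odd}(S;\Z)=H^{\rm even}(G;\Z^-)\,\tau=0$, so (1) follows from \eqref{e:bott}.

For (2), the Thom isomorphism for $\ell\Rt$ allows us to assume that $\ell=0$. Consider the cofibre sequence $(G/G_0)_+\to S^0\to S^{\Rt}$. Since $ku^{\rm odd}(BG_0)=0$, restriction to $S^0$ embeds $ku_G^{\rm even}(S^{\Rt})$ in $ku^{\rm even}(BG)$. It sends $\theta$ to $w$, so $(1+t^2)\theta=0$ by \eqref{e:rel}. Hence
\[
w\theta=(1+t)u\,\theta=t(1-t)u\,\theta=tvu^2\theta.
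\]

For (3), the mod $2$ Thom class of $(\ell+2)\Rt$ restricts to that of $(\ell+1)\Rt$, multiplied by the mod $2$ Euler class $x$ of the remaining summand.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Perform surgery on loops that form a basis of $H_1(W;\Q)$, with framings compatible with the spin structure. This does not change the boundary or the rational intersection form, so we may assume that $b_1(W)=0$. Let $k=\lfloor b/2\rfloor$. By Theorem~\ref{t:SW}, we have to show that
\[
h\le 2m+3(N+1)k+N.
\]

Since $b+1\le 2k+2$, suspending $f$ and composing with an inclusion gives a $G$-map
\[
I'\longrightarrow S^{(\ell+2k+2)\Rt\,\oplus\,m\Quat}.
\]
The target is the compactification of a complex representation. Let $\alpha\in ku_G^{\rm even}(I')$ be the pull-back of its Thom class. By Theorem~\ref{t:SW}(1) and Lemma~\ref{l:ku}(2),
\[
\iota^*\alpha=u^{2m}w^k\theta=t^kv^ku^{2m+2k}\theta.
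\]

We construct classes $\alpha_k,\dots,\alpha_0\in ku_G^{\rm even}(I')$ such that
\begin{equation}\label{e:induct}
\iota^*\alpha_i=v^i\,u^{2m+2k+(3N+1)(k-i)}\,\theta.
\end{equation}
Take $\alpha_k=t^{-k}\alpha$, and suppose that $\alpha_i$ has been constructed for some $i\ge1$. Since $\iota^*\alpha_i$ is a multiple of $v$, the class $\rho(\alpha_i)\in\Hc(\Z^-)$ lies in the kernel of $\iota^*$. By Lemma~\ref{l:torsion}(3), $\rho(u^{3N+1}\alpha_i)=0$. By \eqref{e:bott}, there is a class $\alpha_{i-1}$ with
\[
v\,\alpha_{i-1}=u^{3N+1}\alpha_i.
\]
Applying $\iota^*$ and cancelling $v$, as Lemma~\ref{l:ku}(1) allows, gives \eqref{e:induct} for $i-1$.

Let $z\in\Hc(\F)$ be the reduction of $\rho(\alpha_0)$. By Lemma~\ref{l:ku}(3), $\iota^*z=x\,u^{2m+3(N+1)k}\tau$. Lemma~\ref{l:torsion}(2) now gives the required bound on $h$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:embed}]
Let $\beta(Y)$ be the least second Betti number of a spin filling of $Y$. It is a length function on $\Theta^3_\Z$. A homology sphere in $\#^k(S^2\times S^2)$ cuts it into two spin pieces whose second Betti numbers add up to $2k$, so $\beta\le\varepsilon$. By \eqref{e:b2} and Theorem~\ref{t:HF},
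\[
\varepsilon(\#^nY)\ge\frac{n\,|d(Y)|}{5(N(Y)+1)}.
\]
For the second statement, repeat the proof of Theorem~\ref{t:knots}(2) with $(\Theta^3_\Z,\beta,d)$ in place of $(\Con,g_4,\delta_q)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:conway}]
For any knot $K$ in place of $C$, Proposition~\ref{p:cover}, Theorem~\ref{t:HF}, and \eqref{e:b2} give
\[
|n|\,|\delta_q(K)|\le10\,(N_q(K)+1)\bigl(q\,b_2(X)+2(q-1)g\bigr).
\]
For the Conway knot, $\delta_4(C)\neq0$ by the proof of~\cite[Theorem~1.2]{GP}.
\end{proof}

\begin{remark}\label{r:sharp}
Let $N\geq 1$ and $Y=S^3_{1/2}(T_{2,4N-1})$. The surgery formula gives $d(Y)=-2N$ and $N(Y)=N$. Attaching 2-handles along the $0$-framed knot and a $(-2)$-framed meridian gives a spin filling of $Y$ with $\sigma=0$ and $b^+=1$, for which Theorem~\ref{t:main} is an equality. For the boundary sum of $b$ copies of this filling, the left-hand side is $bN$. So the leading term $\frac32Nb^+$ of our bound cannot be lowered below $Nb^+$. We do not know the optimal coefficient.
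\end{remark}

\section{Rank-expanding satellites}\label{s:sat}

In this section we prove Theorem~\ref{t:sat}, by showing that $\delta_q$ is unbounded on the knots $P(nT)$. From now on $T$ is the left-handed trefoil.

Let $\eta$ be a framed knot in a 3-manifold, and let $J$ be a null-homologous knot in a rational homology sphere. \emph{Infection} along $\eta$ by $J$ replaces a neighbourhood of $\eta$ with the exterior of $J$. The meridian of $J$ is glued to the framing curve of $\eta$, and the longitude of $J$ to the meridian of $\eta$.

To form the \emph{Bing double} $B(\eta)$, cut the framing annulus of $\eta$ into two rectangles, and let their boundaries clasp at both cuts, once with each handedness. The unknot $O$ and the Bing double of its meridian form the Borromean rings, and $(-1,-1)$-surgery on this Bing double turns $O$ into $T$. Therefore infection along $\eta$ by $nT$, for $n\geq 1$, is $(-1)$-surgery on every component of the Bing doubles of $n$ parallel copies of $\eta$. The next lemma lets us merge two such infections.

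\begin{lemma}\label{l:bing}
Let $\eta$ be a band sum of framed knots $\eta'$ and $\eta''$, with the induced framing. Then $B(\eta)$ is obtained from $B(\eta')\cup B(\eta'')$ by two band moves, each joining a component of $B(\eta')$ to a component of $B(\eta'')$.
\end{lemma}

\begin{proof}
Shorten the band, so that in a small box the two framing annuli are flat parallel strips, exchanged by a reflection of the box. Slide one clasp of each Bing double into the box, choosing them of opposite handedness and placing them symmetrically. The box now contains a clasp tangle and its mirror image.

The product of the clasp tangle with an interval is a cobordism from this configuration to the tangle of four parallel arcs joining each endpoint to its reflection. The clasp tangle is boundary-parallel, so this cobordism consists of two saddles, each joining an arc to its mirror image. The resulting link runs along the band sum of the two annuli, and it has two clasps left, of opposite handedness. This is $B(\eta)$.
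\end{proof}

After the corresponding handle slides, the framings will be $-2$ rather than $-1$. Accordingly, let $Q=\mathbb{RP}^3\#\mathbb{RP}^3$ be the result of $(-2,-2)$-surgery on two components of the Borromean rings, and let $J\subset Q$ be the third component. Let $(Q_n,J_n)$ be the connected sum of $n$ copies of $(Q,J)$. For a spin$^c$ structure $\ft$ on $Q$, write $\ft_n=\#^n\ft$.

\begin{lemma}\label{l:J}
There is a spin$^c$ structure $\ft$ on $Q$ with the following property. Let $n,r\ge1$, let $Q_{n,r}$ be the $(-r)$-surgery on $J_n$, and let $\ft'$ be a spin$^c$ structure on $Q_{n,r}$ that agrees with $\ft_n$ on the exterior of $J_n$. Then
\[
d(Q_{n,r},\ft')\ge d(Q_n,\ft_n)+n-2r.
\]
\end{lemma}

\begin{proof}
The knot $J$ bounds a punctured torus that misses the other two Borromean components. Up to sign, its rational Seifert matrix is $\left[\begin{smallmatrix}1/2&1\\0&1/2\end{smallmatrix}\right]$, so its Alexander polynomial is a multiple of $(1+t)^2$. Hence the knot Floer homology of the mirror $\bar J\subset-Q$ is supported in Alexander gradings $-1,0,1$, and it is non-zero in grading $1$ for some spin$^c$ structure $\ft$. Like every spin$^c$ structure on $Q$, this one is self-conjugate.

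All positive integral surgeries on the Borromean rings are L-spaces; see~\cite[Section~2]{GLLM}. So $\bar J$ is a knot in an L-space whose large surgeries are L-spaces, and its knot Floer complex in each spin$^c$ structure is a staircase (\cite[Section~3]{OS05}; see~\cite[Section~3]{RR} for ambient manifolds other than $S^3$). The complex of $\bar J$ in $\ft$ is therefore that of $T_{2,3}$, shifted in degree by $d(-Q,\ft)$. By the K\"unneth formula, the complex of $\bar J_n$ in $\ft_n$ is that of $nT_{2,3}$, shifted by $d(-Q_n,\ft_n)$.

The integer surgery formula~\cite{OS08} computes the Floer homology of $-Q_{n,r}$, in the $r$ spin$^c$ structures under consideration, from this complex. By~\cite[Proposition~1.6]{NW}, for some $0\le i<r$ we have
\[
d(-Q_{n,r},\ft')=d(-Q_n,\ft_n)+d(S^3_r(O),i)-2\max\{V_i,V_{r-i}\},
\]
where $V_i=V_i(nT_{2,3})=\max\{0,\lceil (n-i)/2\rceil\}$. The lemma follows, because $d(S^3_r(O),i)\le r$ and $2V_i\ge n-r$.
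\end{proof}

The key estimate is the following. The second cobordism in its proof, a 2-handle attached along a splicing torus, is a device also used in~\cite{HP}.

\begin{proposition}\label{p:growth}
Let $P$ and $q$ be as in Theorem~\ref{t:sat}. After possibly replacing $P$ with its mirror image, there is a constant $c$ such that $\delta_q(P(nT))\ge2n-c$ for all $n\ge1$.
\end{proposition}

\begin{proof}
Let $Y=\Sigma_q(P(O))$ and $Y_n=\Sigma_q(P(nT))$. Frame each $\eta_i$ by lifting the Seifert framing of the axis. Since $P$ has winding number zero, $Y_n$ is obtained from $Y$ by infection by $nT$ along every $\eta_i$.

Choose $i\neq j$ with $\lk(\eta_i,\eta_j)\neq0$. A band sum of $\eta_i$ with $\eta_j$ and a band sum of $\eta_i$ with the reverse of $\eta_j$ have self-linking numbers that differ by $4\lk(\eta_i,\eta_j)$. So one of them, which we call $\eta$, has self-linking number $\lambda\ne0$. Mirroring $P$ if necessary, we assume that $\lambda>0$. Fix an integer $r>1/\lambda$. Let $Y_n'$ be the result of infecting $Y$ along $\eta$ by $J_n$. We first compare $Y_n$ with $Y_n'$, and then $Y_n'$ with $Q_{n,r}$.

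Let $Z$ be the cobordism from $Y$ to $Y_n$ obtained by attaching $(-1)$-framed 2-handles along the Bing doubles of $n$ parallel copies of each of $\eta_0,\dots,\eta_{q-1}$. The attaching circles are null-homologous and have pairwise linking number zero, so the intersection form of $Z$ is $\langle-1\rangle^{\oplus2nq}$. Using nested bands, join the parallel copies of $\eta_i$ to those of $\eta_j$, so as to get $n$ parallel copies of $\eta$. Perform the band moves of Lemma~\ref{l:bing} as handle slides. The $2n$ handles that have been slid are now attached, with framing $-2$, along the Bing doubles of $n$ parallel copies of $\eta$. Attaching them first, we decompose
\[
Z=Z_1\cup_{Y_n'}Z_2,
\]
where $Z_1$ has intersection form $\langle-2\rangle^{\oplus2n}$ and $Z_2$ is negative definite.

Let $\ft$ be as in Lemma~\ref{l:J}. It extends over the trace of the $(-2,-2)$-surgery defining $Q$, with first Chern class taking values $(a_1,a_2)\in\{0,2\}^2$ on the two handles, and
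\[
d(Q,\ft)=\tfrac18(2-a_1^2)+\tfrac18(2-a_2^2).
\]
Since $Z$ consists of 2-handles, the spin$^c$ structure $\s_0$ on $Y_n$ extends to some $\s$ on $Z$. The Poincar\'e duals of the $(-1)$-classes restrict trivially to the boundary. By adding them to $\s$, we can make $c_1(\s)$ take any prescribed values $\pm1$ on these classes. We choose the signs so that $c_1(\s)$ takes the values $(a_1,a_2)$ on each of the $n$ pairs of handles of $Z_1$. Then $\s$ agrees with $\ft_n$ on the exterior of $J_n$ in $Y_n'$, and
\[
\Delta(Z_2,\s)=\Delta(Z,\s)-\Delta(Z_1,\s)=-d(Q_n,\ft_n).
\]
By Theorem~\ref{t:HF},
\begin{equation}\label{e:step1}
d(Y_n,\s_0)\ge d(Y_n',\s)-d(Q_n,\ft_n).
\end{equation}

Next, let $\gamma\subset Y_n'$ be the curve of slope $-r$ on the boundary of the exterior of $J_n$. Attach a 2-handle along $\gamma$, with the framing given by this torus. We obtain a cobordism $Z_3$ from $Y_n'$ to $Y''\#Q_{n,r}$, where $Y''$ is the Dehn filling of the exterior of $\eta$ along $\gamma$. The manifold $Y''$ does not depend on $n$.

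Surgery on the Bing doubles affects neither the order of $\gamma$ in homology nor its self-linking number, so both can be computed in $Y$. There, $\gamma$ is the sum of the meridian of $\eta$ and $-r$ times the framing curve, and its self-linking number is $r^2\lambda-r>0$. Hence $Z_3$ is positive definite, $Y''$ is a rational homology sphere, and $H_2(Z_3)$ contains a class whose square $\kappa>0$ does not depend on $n$.

Extend $\s|_{Y_n'}$ over $Z_3$. After adding a multiple of the Poincar\'e dual of that class, the extension satisfies $c_1^2\le\kappa$. Its restriction to $Q_{n,r}$ agrees with $\ft_n$ on the exterior of $J_n$. Now $-Z_3$ is a negative definite cobordism from $Y''\#Q_{n,r}$ to $Y_n'$. Theorem~\ref{t:HF} and Lemma~\ref{l:J} give
\begin{equation}\label{e:step2}
d(Y_n',\s)\ge\min_{\s''}d(Y'',\s'')+d(Q_n,\ft_n)+n-2r-\frac\kappa4.
\end{equation}
Adding \eqref{e:step1} and \eqref{e:step2}, we see that $d(Y_n,\s_0)-n$ is bounded below independently of $n$.
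\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:sat}]
A pattern of winding number zero bounds an oriented surface in the solid torus, so $g_4(P(K))$ is bounded independently of $K$. By Proposition~\ref{p:growth}, $\delta_q$ is unbounded on $\{P(nT)\}_{n\in\Z}$. (If $P$ had to be replaced with its mirror $\bar P$, note that $\bar P(nT)$ is the mirror image of $P(-nT)$.) Theorem~\ref{t:knots}(2) completes the proof.
\end{proof}

\begin{remark}\label{r:eta}
Let $\Lambda(t)\in\Q(t)$ be the equivariant self-linking of the $0$-framed axis in the infinite cyclic cover of the exterior of $P(O)$, that is, the function of Kojima and Yamasaki~\cite{KY}. Its poles are roots of the Alexander polynomial of $P(O)$, and $\Lambda(1)=0$. The linking matrix of the framed lifts $\eta_0,\dots,\eta_{q-1}$ is circulant, with eigenvalues $\Lambda(\zeta)$ for $\zeta^q=1$. In particular its rows sum to zero, so if it is non-zero then it has a non-zero entry off the diagonal. Since a non-zero rational function has finitely many zeros, the hypothesis of Theorem~\ref{t:sat} holds if and only if $\Lambda\ne0$.
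\end{remark}

\end{document}
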